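\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\pts}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\newcommand{\trdeg}{\operatorname{trdeg}}
\newcommand{\ZZ}{\mathbf Z}

\begin{document}

\title{Two point sets in space span many distinct distances}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine, up to a factor of $m^\eps$, the least number of distinct distances between a set of $m$ points and a set of $n\ge m$ points in $\RR^3$. It is $\min\{m,(mn)^{1/3}\}$. Nothing is assumed about the position of either set.

We count quadruples as in the Elekes--Sharir framework, and view each quadruple as a pair of orthogonal points on a six-dimensional quadric. The main step is a structure theorem for such pairs. It is obtained from polynomial partitioning of constant degree, together with a bound for rich points on a four-dimensional quadric. Unlike the recent solutions of the problem for a single set, the argument allows the points to be concentrated on planes or curves, as they are in the extremal examples.
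\end{abstract}

\section{Introduction}

For finite sets $\pts_1,\pts_2\subset\RR^d$, write $D(\pts_1,\pts_2)$ for the number of values taken by the distance $\|ap\|$, where $a\in\pts_1$ and $p\in\pts_2$. Let $D_d(m,n)$ be the smallest such number when $|\pts_1|=m\le n=|\pts_2|$. The case $\pts_1=\pts_2$ is the distinct distances problem of Erd\H os \cite{Erd46}. For that case Guth and Katz \cite{GK15} proved the bound $\Omega(n/\log n)$ in the plane. Very recently Tidor, Yu, and Zakharov \cite{TYZ26} obtained $n^{2/3-o(1)}$ in $\RR^3$, and OpenAI \cite{OAI26} obtained the optimal bound $\Omega_d(n^{2/d})$ for all $d\ge3$.

The bipartite problem, which also goes back to Erd\H os (see \cite[Problem 661]{Bloom}), behaves differently. Lenz's example of two orthogonal circles gives $D_d(m,n)=1$ for every $d\ge4$. In the plane, Elekes \cite{Ele95} showed that $D_2(m,n)=O(\sqrt{mn})$ for $2\le m\le n^{1/3}$. Mathialagan \cite{Mat21} proved that this is tight, and that $D_2(m,n)=\Omega(\sqrt{mn}/\log n)$ for larger $m$. This leaves dimension three. There Zahl's bound for unit distances \cite{Zahl19} gives $D_3(n,n)=\Omega(n^{99/197-\eps})$, and we know of no published lower bound with the correct exponent. We find the exponent for all $m$ and $n$.

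\begin{theorem}\label{th:main}
For every $\eps>0$ and all $m\le n$,
\[
D_3(m,n)=\Omega_\eps\left(m^{-\eps}\min\{m,(mn)^{1/3}\}\right)
\quad\text{and}\quad
D_3(m,n)=O\left(\min\{m,(mn)^{1/3}\}\right).
\]
\end{theorem}

The upper bound is the easy half. Placing $\pts_2$ on a circle and $\pts_1$ on its axis gives at most $m$ distances. For $n\le m^2$ we use a variant of Elekes's construction. Put $s=\lceil(m^2/n)^{1/3}\rceil$ and $t=\lceil(n^2/m)^{1/3}\rceil$, and, with all parameters integers, take
\begin{align*}
\pts_1&=\{(\sqrt{i-y^2},\,0,\,y): 1\le y\le s,\ s^2<i\le s^2+st\},\\
\pts_2&=\{(0,\,\sqrt{j-z^2},\,z): 1\le z\le t,\ t^2<j\le t^2+st\}.
\end{align*}
These sets have $s^2t\ge m$ and $st^2\ge n$ points. The squared distances $i+j-2yz$ take $O(st)=O((mn)^{1/3})$ values.

These examples also show why the arguments of \cite{OAI26,TYZ26} do not apply as they stand, even when $m=n$. Both begin by observing that a set with few distances has few points on any plane or circle. Here each of the two sets lies in a plane.

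The lower bound comes from an estimate for the set $Q(\pts_1,\pts_2)$ of quadruples $(a,p,b,q)$ with $a,b\in\pts_1$, $p,q\in\pts_2$, and $\|ap\|=\|bq\|$.

\begin{theorem}\label{th:quadruples}
Let $\pts_1,\pts_2\subset\RR^3$ have $m$ and $n\ge m$ points. Then for every $\eps>0$,
\[
|Q(\pts_1,\pts_2)|=O_\eps\left(n^\eps\left((mn)^{5/3}+mn^2\right)\right).
\]
\end{theorem}

By the examples above, neither term can be improved. The theorem also bears on Erd\H os's question about subsets with no repeated distance. Conlon et al.\ \cite{CFG15} showed that any $n$ points in $\RR^3$ contain such a subset of size $\Omega(n^{1/6})$.

\begin{corollary}\label{co:subset}
Every set of $n$ points in $\RR^3$ contains $\Omega_\eps(n^{2/9-\eps})$ points whose pairwise distances are all different.
\end{corollary}

Our method does not remove the $\eps$ from Theorem \ref{th:main}. In particular it does not decide whether $D_3(n,n)$ can be $o(n^{2/3})$. We expect that it cannot.

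\begin{conjecture}
For all $m\le n$ we have $D_3(m,n)=\Theta(\min\{m,(mn)^{1/3}\})$.
\end{conjecture}

Here is an outline of the proof. Counting quadruples through rigid motions is the approach of Elekes and Sharir \cite{ES11}, which was adapted to two sets in \cite{Mat21} and to higher dimensions by Bardwell-Evans and Sheffer \cite{BES19}. As in \cite{TYZ26}, we treat a pair of points as one point of a six-dimensional space, and we use the skew-symmetric coordinates of \cite{BES19,OAI26}. A quadruple then becomes a pair of orthogonal points on a quadric. We show that if there are too many such pairs, then a typical point lies on a curve, or on a larger variety, all of whose points are orthogonal to its neighbors. For our product sets this reduces the count to a crossing number argument.

To prove this dichotomy we partition repeatedly with polynomials of constant degree, as in \cite{FPSSZ17,Guth15,ST12}. Such varieties may appear inside the cells without being present in the whole configuration. Guth \cite{Guth15} handles the analogous problem for lines in $\RR^3$ by merging the surfaces found in different cells. Our replacement for this is an induction on the dimensions of the varieties.

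Section \ref{sec:prelims} sets up the language and states the two results behind the proof, Theorems \ref{th:structure} and \ref{th:rich}. Section \ref{sec:main} deduces everything stated above. Theorem \ref{th:structure} is proved in Section \ref{sec:structure}, and Theorem \ref{th:rich} in Section \ref{sec:rich}.

\section{Preliminaries}\label{sec:prelims}

Give $\RR^8=\RR\times\RR^3\times\RR^3\times\RR$ the form of signature $(4,4)$
\[
\langle(s,u,v,t),(s',u',v',t')\rangle=2u\cdot u'-2v\cdot v'-st'-ts',
\]
and let $\Omega$ be the six-dimensional projective quadric of its isotropic points. The map $\iota(u,v)=[1:u:v:|u|^2-|v|^2]$ identifies $\RR^3\times\RR^3$ with an affine part of $\Omega$, and
\begin{equation}\label{eq:orth}
\iota(u,v)\perp\iota(u',v')\iff\|uu'\|=\|vv'\|.
\end{equation}
The dimension of a linear subspace always means its vector space dimension. A projective $3$-space contained in $\Omega$ is a \emph{solid}. The solids form two families, and two distinct solids of one family are disjoint or meet in a line. Every plane in $\Omega$ lies in exactly two solids.

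Unless we say otherwise, a \emph{variety} is a real algebraic set, and dimension and irreducibility refer to its real points. An intersection of boundedly many varieties of bounded degree has boundedly many irreducible components, all of bounded degree. For an irreducible $X\subseteq\Omega$ we set
\[
w(X)=\max\{3-\dim X,\,1\}.
\]
We call $X$ \emph{small} if $\dim X\le2$ or $X$ is a solid.

\medskip
We count with Hrushovski's coarse dimension \cite{Hru13}; see also \cite[Section 2]{BB21}. Take a nonprincipal ultrapower, indexed by $\mathbb N$, of $(\mathbb V_{\omega+\omega},\in,<)$, where $<$ is a well-ordering. Point sets, polynomials, and varieties are all elements of this structure, and theorems about them transfer to the ultrapower. Let $\RR^*$ be its field of reals. Varieties over $\RR^*$ will always have standard finite degree.

Fix an infinite integer $\xi$. A \emph{base} is a countable set $B$ of elements of the ultrapower that contains $\xi$, and $Bx$ stands for $B\cup\{x\}$. For an internally finite set $S$, let $\delta(S)$ be the standard part of $\log|S|/\log\xi$. Put
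\[
\delta(x/B)=\inf\{\delta(S): x\in S,\ S\text{ is definable over }B\}.
\]
This will be finite for all the elements that we count. We use three standard facts.
\begin{itemize}
\item[(D1)] $\delta(xy/B)=\delta(y/B)+\delta(x/By)$.
\item[(D2)] A $B$-definable set $S$ contains an $x$ with $\delta(x/B)=\delta(S)$.
\item[(D3)] Given $x$ and $y$, there is an $x'$ with the same type as $x$ over $B$ and with $\delta(x'/By)=\delta(x/B)$.
\end{itemize}
Thus $\delta$ obeys the same basic rules as entropy. The quantity
\[
I(x;y/B)=\delta(x/B)-\delta(x/By)
\]
is symmetric and nonnegative, and $I(x';y/B)\le I(x;y/B)+\delta(x'/Bx)$. One should think of $(x,y)$ as a typical edge of a bipartite graph of density $\xi^{-I}$. Because of the well-ordering, each member of a $B$-definable set of standard finite size is $B$-definable. In particular, the $B$-definable elements of $\RR^*$ form a real closed field $K_B$.

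The next lemma is polynomial partitioning in this language.

\begin{lemma}\label{le:partition}
Let $z$ be a tuple over $\RR^*$ with $d=\trdeg(z/K_B)\ge1$, and let $y_1,y_2$ satisfy $\trdeg(z/K_{By_i})\le d_i$. For all $\eta,\eps>0$ there are $u\in[0,\eta]$ and an element $c$, definable over $Bz$, such that
\[
|\delta(c/B)-du|\le\eps,\qquad \delta(c/By_i)\le d_iu+\eps,
\]
and either $u=\eta$ or $\trdeg(z/K_{Bc})<d$.
\end{lemma}

\begin{proof}
We may replace $z$ by $d$ of its coordinates that are algebraically independent. Choose a $B$-definable set $S\ni z$ with $\delta(S)\le\delta(z/B)+\eps/2$. For any $D$ and any finite $S'\subset\RR^d$, some nonzero polynomial of degree at most $D$ cuts $\RR^d$ into $O(D^d)$ cells, each containing $O(|S'|/D^d)$ points of $S'$ \cite{GK15}. A variety of dimension at most $d_i$ and bounded degree meets $O(D^{d_i})$ of the cells \cite{BB12,ST12}.

Fix a large standard $D$, and partition $S$ recursively to depth $\lfloor\eta\log\xi/\log D\rfloor$. Let $c$ be the deepest node that contains $z$, let $j$ be its depth, and let $u$ be the standard part of $j\log D/\log\xi$. Note that $\delta(j/B)=0$. For a constant $C$ independent of $D$, there are at most $(CD^d)^j$ nodes of depth $j$, and each has at most $(C/D^d)^j|S|$ points. At most $(CD^{d_i})^j$ of them meet a fixed $By_i$-definable variety of dimension at most $d_i$ through $z$. For large $D$, these bounds and (D1) give the inequalities. If $j$ is not the full depth, then $z$ is a zero of the polynomial used at $c$, so its transcendence degree drops.
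\end{proof}

Let $X$ be an irreducible variety contained in a variety $Y$. We say that $X$ \emph{grows inside} $Y$ over $B$ if for every $\theta>0$ there is an irreducible $V$ with
\[
X\subsetneq V\subseteq Y\qquad\text{and}\qquad\delta(V/BX)\le\theta .
\]
Failure to grow can be turned into an ordinary non-degeneracy condition.

\begin{lemma}\label{le:model}
Suppose that $X$ does not grow inside $Y$ over $B$. Given $\Delta$ and a small $\eps>0$, there are internally finite sets $\mathcal X,\mathcal Y$ and an integer $k$ with
\[
\delta(\mathcal X)\ge\delta(X/B),\qquad \delta(\mathcal Y)\le\delta(Y/B)+\eps,\qquad k\ge\xi^{\delta(Y/BX)-\eps},
\]
and with the following property. Each $X'\in\mathcal X$ is contained in the $k$ members of a set $\mathcal Y_{X'}\subseteq\mathcal Y$, and every irreducible $V\supsetneq X'$ of degree at most $\Delta$ lies in fewer than $k/10$ members of $\mathcal Y_{X'}$. Moreover, the pairs $(X',Y')$ with $Y'\in\mathcal Y_{X'}$ may be required to lie in any given $B$-definable set that contains $(X,Y)$.
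\end{lemma}

\begin{proof}
Take a rational $q$ with $\delta(Y/BX)-\eps<q<\delta(Y/BX)$, and put $k=\lceil\xi^q\rceil$. Choose a $B$-definable graph of pairs $X'\subseteq Y'$ that contains $(X,Y)$, whose second vertex class $\mathcal Y$ is as small as required, and in which every $X'$ has at most $\xi^{q+2\eps}$ neighbors. For each $X'$, as long as some irreducible $V\supsetneq X'$ of degree at most $\Delta$ lies in at least $k/10$ remaining neighbors, delete those neighbors. This takes at most $10\xi^{2\eps}$ rounds.

If $(X,Y)$ were deleted, the responsible $V$ would have $\delta(V/BX)\le2\eps$, which is impossible for small $\eps$. So $Y$ remains, and hence $X$ has at least $k$ remaining neighbors. Let $\mathcal X$ consist of the $X'$ with at least $k$ remaining neighbors, and keep $k$ neighbors for each.
\end{proof}

\begin{lemma}\label{le:bezout}
Let $X\subseteq Y\subseteq\Omega$ be irreducible, with $Y$ small. If $X$ does not grow inside $Y$ over $B$, then
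\[
\delta(X/B)\le\bigl(w(X)-w(Y)+1\bigr)\,I(X;Y/B).
\]
\end{lemma}

\begin{proof}
We may assume that $X\ne Y$. Apply Lemma \ref{le:model} with a large $\Delta$, and put $M=|\mathcal Y|$. We require the members of $\mathcal X$ and $\mathcal Y$ to be irreducible, of bounded degree, and of the same dimensions as $X$ and $Y$. If $Y$ is a solid, we require the members of $\mathcal Y$ to be solids of its family.

Let $N(V)$ be the number of members of $\mathcal X$ contained in $V$, where $V$ is irreducible of bounded degree. If $\dim V=\dim X$ then $N(V)\le1$. If $\dim V>\dim X$, then each $X'\subset V$ lies in at least $0.9k$ members of $\mathcal Y$ that do not contain $V$. Hence
\[
0.9k\,N(V)\le\sum_{Y'\not\supseteq V}N(V\cap Y').
\]
Each $V\cap Y'$ here has $O(1)$ components, all of dimension less than $\dim V$, and of dimension at most one when $V$ is a solid in $\mathcal Y$. By induction, $N(Y')=O((M/k)^{w(X)-w(Y)})$ for all $Y'\in\mathcal Y$. Finally, $k|\mathcal X|\le\sum_{Y'}N(Y')$ and $M/k\le\xi^{I(X;Y/B)+3\eps}$. Let $\eps$ tend to zero.
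\end{proof}

We can now state the structure theorem. Two varieties are orthogonal if their linear spans are.

\begin{theorem}\label{th:structure}
Let $X_1,X_2\subseteq\Omega$ be orthogonal irreducible varieties, and put $I=I(X_1;X_2/B)$. For every $\theta>0$ there are $i\in\{1,2\}$ and a small irreducible variety $Y$ such that $X_i\subseteq Y\subseteq\Omega$, $Y\perp X_{3-i}$, and
\[
\delta(Y/BX_i)\le\theta,\qquad \delta(Y/B)\le w(Y)I+\theta .
\]
\end{theorem}

We apply it only when $X_1$ and $X_2$ are points, but the induction needs the general statement. One case of the induction is not covered by partitioning, and for it we use the following bound, which is an ordinary finite statement.

\begin{theorem}\label{th:rich}
There is a constant $C$ with the following property. Let $\mathcal S$ be a set of $M$ nondegenerate $3$-dimensional subspaces of $\RR^8$ that all contain a fixed $2$-dimensional subspace $S_0$. Let $\mathcal X\subset\Omega$ be finite, and let $k\ge C\sqrt M$. Suppose that each $x\in\mathcal X$ is orthogonal to the $k$ members of a set $\mathcal S_x\subseteq\mathcal S$, and that every line or conic of $\Omega$ through $x$ is orthogonal to fewer than $k/10$ members of $\mathcal S_x$. Then $|\mathcal X|=O(M^{3/2})$.
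\end{theorem}

\section{The proof of Theorems \ref{th:main} and \ref{th:quadruples}}\label{sec:main}

We begin with Theorem \ref{th:quadruples}. If it fails for some $\eps$, then a sequence of counterexamples gives internal sets $\pts_1,\pts_2$ with $n$ infinite. Take $\xi=n$ and the base $B_0=\{\xi,\pts_1,\pts_2\}$, which we omit from the notation. Put $h=\delta(\pts_1)+\delta(\pts_2)$. Then
\begin{equation}\label{eq:toomany}
\delta(Q(\pts_1,\pts_2))\ge\eps+\max\{5h/3,\ h+1\}.
\end{equation}

By (D2), there is a quadruple $(a,p,b,q)$ whose coarse dimension is that of $Q(\pts_1,\pts_2)$. Let $r=\|ap\|$. We may assume that $\rho=\delta(ap/r)$ is at least $\delta(bq/r)$. Using (D3), replace $(b,q)$ by a pair that has the same type as $(a,p)$ over $r$ and satisfies $\delta(bq/ap)=\rho$. Then $E=\delta(apbq)=\delta(r)+2\rho$ is still at least the right side of \eqref{eq:toomany}. Since $\delta(r)+\rho=\delta(ap)\le h$, we get
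\begin{equation}\label{eq:rho}
\rho\ge\eps+\max\{2h/3,\ 1\}.
\end{equation}

By \eqref{eq:orth}, the points $x_1=\iota(a,q)$ and $x_2=\iota(p,b)$ are orthogonal. We have $\delta(x_i)\le h$ and $I=I(x_1;x_2)=\delta(x_1)+\delta(x_2)-E$. Apply Theorem \ref{th:structure} with $\theta=\eps/10$. By the symmetry between $(a,p)$ and $(b,q)$, we may assume that $i=1$. If $Y$ is a point, then $\delta(x_1)\le3I+\theta$. This gives $E\le5h/3+\theta$, a contradiction.

So $Y$ has positive dimension. Its affine part is an infinite set $\Gamma\subset(\RR^*)^3\times(\RR^*)^3$ with $\delta(\Gamma/aq)\le\theta$, such that
\[
\|a'p\|=\|bq'\|\qquad\text{for all }(a',q')\in\Gamma .
\]
Suppose that $a'=a$ throughout $\Gamma$. Then the points $q'$ lie on the sphere of radius $r$ about $b$, so three of them are not collinear. Hence $\Gamma$ and $r$ determine $b$ up to two choices. This gives $\delta(pb/aq)\le\delta(p)+\theta$, so $E\le h+1+\theta$, again a contradiction. In the same way, $q'=q$ cannot hold throughout $\Gamma$.

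Choose $(a',q')\in\Gamma$ with $a'\ne a$, definably from $\Gamma$ and $a$. Then $p$ lies on the intersection $\gamma$ of the sphere of radius $r$ about $a$ with the sphere of radius $\|bq'\|$ about $a'$. This is a circle, possibly of radius zero, and $\delta(\gamma/arbq)\le\theta$. Similarly, $b$ lies on a circle $\gamma'$ on the sphere of radius $r$ about $q$, with $\delta(\gamma'/qrap)\le\theta$.

We transfer the second fact to the pair $(a,p)$. Since $(b,q)$ and $(a,p)$ have the same type over $r$, there is a pair $(b^*,q^*)$ such that $(b^*,q^*,a,p)$ has the same type over $r$ as $(a,p,b,q)$. By (D3), we can choose it with $\delta(b^*q^*/apbq)=\delta(b^*q^*/ap)=\rho$. Let $B$ be obtained from $B_0$ by adding $r,b,q,b^*,q^*$. The three pairs together have dimension $3\rho$ over $r$, so $\delta(ap/B)=\rho$. Now $a$ lies on a circle $\gamma^*$ on the sphere of radius $r$ about $p$, and
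\[
\delta(\gamma/Ba)\le\theta,\qquad \delta(\gamma^*/Bp)\le\theta .
\]

It follows that there is a $B$-definable set of tuples $(a,p,\gamma,\gamma^*)$ with these incidences, of coarse dimension at least $\rho$, in which each $a$ and each $p$ occurs with at most $\xi^{2\theta}$ circles. By the pigeonhole principle we obtain a graph $G\subseteq\pts_1\times\pts_2$ with $\delta(G)\ge\rho-4\theta$ and a circle $\gamma_v$ for every vertex $v$. This circle lies on the sphere of radius $r$ about $v$ and contains all the neighbors of $v$. Circles of radius zero account for at most $m+n$ edges, which we discard. Any other circle lies on at most two spheres of radius $r$. At the cost of a constant factor we may therefore assume that, on each side, the circles are distinct. Then any two points of $\pts_2$ have at most two common neighbors.

We finish with Sz\'ekely's argument \cite{Sze97}. Project generically to a plane, and join consecutive neighbors of each $a\in\pts_1$ along $\gamma_a$, perturbing the arcs so that they avoid the other vertices. This draws a multigraph with at most $n$ vertices, at least $|G|-m$ edges, edge multiplicity at most two, and $O(m^2)$ crossings. By the crossing lemma, $|G|=O((mn)^{2/3}+m+n)$. Hence $\rho\le\max\{2h/3,1\}+4\theta$. This contradicts \eqref{eq:rho} and proves Theorem \ref{th:quadruples}.

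\medskip
For the lower bound in Theorem \ref{th:main}, we may assume that $n\le m^2$, since otherwise we can pass to $m^2$ points of $\pts_2$. Then $mn^2\le(mn)^{5/3}$ and $n^\eps\le m^{2\eps}$. The Cauchy--Schwarz inequality gives
\[
D(\pts_1,\pts_2)\ge\frac{(mn)^2}{|Q(\pts_1,\pts_2)|}=\Omega_\eps\left(m^{-2\eps}(mn)^{1/3}\right).
\]
The upper bound was shown in the introduction. \qed

\begin{proof}[Proof of Corollary \ref{co:subset}]
Any $N$ real numbers contain a Sidon set of size $\Omega(\sqrt N)$ \cite{KSS75}. We may therefore assume that no line contains $n^{4/9}$ points of the given set $\pts$.

By Elekes and T\'oth \cite{ET05}, there is a constant $\beta>0$ for which the following holds. The number of planes that contain at least $k$ points of $\pts$, with at most a $\beta$ fraction of them on any line, is $O(n^3/k^4+n^2/k^2)$. A plane is the bisector of at most $n$ pairs. Summing over dyadic $k\ge\sqrt n$, the bisectors of this kind account for $O(n^{5/2})$ isosceles triples. Every other bisector contains $O(\sqrt n)$ points, so there are $O(n^{5/2})$ isosceles triples in all.

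Keep each point with probability $n^{-7/9-\eps}$. By Theorem \ref{th:quadruples}, we expect $o(n^{2/9-\eps})$ surviving quadruples of four distinct points, and the same holds for the isosceles triples. Delete one point from each.
\end{proof}

\section{The proof of Theorem \ref{th:structure}}\label{sec:structure}

We first prove a lemma about curves, which is a form of the Guth--Katz bound for two-rich points. Its proof follows the plan of \cite{Guth15}.

\begin{lemma}\label{le:curves}
Let $x$ be a point of an irreducible curve $Y\subseteq\Omega$. Suppose that $\delta(Y/Bx)>0$ and $\delta(x/B)<3\delta(x/BY)$. Then $x$ lies on an irreducible surface $\Sigma\subseteq\Omega$, definable over $Bx$, with $\delta(x/B\Sigma)\ge2\delta(x/BY)$.
\end{lemma}

\begin{proof}
Put $e=3\delta(x/BY)-\delta(x/B)$ and $\eta=e/20$. Starting from $B_0=B$, apply Lemma \ref{le:partition} to $x$, with $y_1=Y$ and $d_1=1$, as long as $\trdeg(x/K_{B_j})\ge3$. Each time, put $B_{j+1}=B_jc$. All the new elements are definable over $Bx$.

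Write $h_j=\delta(x/B_j)$ and $t_j=\delta(x/B_jY)$. A step lowers $h_j$ by at least $3u-\eps$ and lowers $t_j$ by at most $u+\eps$. So the process stops after boundedly many steps, say $J$, and for small $\eps$ we have
\[
3t_j-h_j>8\eta\qquad\text{for all }j .
\]
At the end, $x$ lies on an irreducible variety $\Sigma\subseteq\Omega$ of dimension at most two that is definable over $B_J$. Since $t_J>0$, the set $Y\cap\Sigma$ is infinite, so $Y\subseteq\Sigma$. Since $\delta(Y/Bx)>0$, we have $Y\ne\Sigma$, so $\Sigma$ is a surface.

The point $x$ does not grow inside $Y$ over $B_j\Sigma$. Lemma \ref{le:bezout} therefore gives $\delta(x/B_j\Sigma)\le2I(x;Y/B_j\Sigma)$, which implies
\begin{equation}\label{eq:surface}
\delta(x/B_j\Sigma)\ge2\delta(x/B_j\Sigma Y)\ge2t_j-2\delta(\Sigma/B_jY).
\end{equation}
We show by downward induction that $\delta(\Sigma/B_jY)=0$. This is clear for $j=J$. If it holds for $j+1$, then $\delta(\Sigma/B_jY)\le2\eta$. By \eqref{eq:surface},
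\[
2\delta(\Sigma/B_j)=2h_j-2\delta(x/B_j\Sigma)\le2h_j-4t_j+8\eta<h_j-t_j\le\delta(Y/B_j).
\]
Hence, by Lemma \ref{le:bezout}, $Y$ grows inside $\Sigma$ over $B_j$. The only irreducible variety that it can grow to is $\Sigma$, which proves the claim. The lemma is now \eqref{eq:surface} for $j=0$.
\end{proof}

We prove Theorem \ref{th:structure}, for all bases at once, by downward induction on $\dim X_1+\dim X_2$. Call the pair \emph{closed} over $B$ if neither $X_i$ grows inside $\Omega\cap X_{3-i}^\perp$. If it is not closed, enlarge one $X_i$ to a variety $V$ with $\delta(V/BX_i)\le\theta/4$. This raises $I$ by at most $\theta/4$, and the induction hypothesis, applied with $\theta/4$, finishes the proof. So assume that the pair is closed. We will use this in the following form.
\begin{itemize}
\item[$(*)$] If a subspace $T$ contains $X_i$, is orthogonal to $X_{3-i}$, and is definable over $BX_i$, then $X_i$ is an irreducible component of $\Omega\cap T$.
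\end{itemize}

Suppose that one of the varieties, say $X_1$, has dimension at least two. Then it is a plane, or its span has dimension at least four. In both cases, a component $Y$ of $\Omega\cap X_1^\perp$ that contains $X_2$ is small. It is definable over $BX_1$, so Lemma \ref{le:bezout} gives $\delta(X_2/B)\le w(X_2)I$. The theorem then holds with $X_2$ itself.

We may now assume that both varieties have dimension at most one. By $(*)$, applied to the spans, each is a point, a line, or a smooth conic. Write $w_i=w(X_i)$, and define the \emph{surpluses}
\[
s_i=\delta(X_i/B)-w_i\,I(X_1;X_2/B).
\]
If some $s_i\le0$, we take $Y=X_i$. Assume, for contradiction, that $e=\min\{s_1,s_2\}>0$. We will enlarge the base repeatedly, so that the surpluses stay positive while $I$ decreases without end. The next lemma shows that the pair stays closed along the way.

\begin{lemma}\label{le:stable}
If the pair is closed over $B$, $s_1,s_2>10\kappa>0$, and $\delta(c/B)\le\kappa$, then the pair is closed over $Bc$.
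\end{lemma}

\begin{proof}
Otherwise there is, say, an irreducible $V$ with $X_1\subsetneq V\subseteq\Omega\cap X_2^\perp$ and $\delta(V/BX_1)\le2\kappa$. Apply the induction hypothesis over $B$ to the pair $(V,X_2)$, with a small $\theta\le\kappa$. It gives a small variety $Y$ with
\[
\delta(Y/B)\le w(Y)(I+2\kappa)+\kappa .
\]
If $Y$ is on the side of $X_2$, then $Y=X_2$ because the pair is closed, and so $s_2\le7\kappa$. Hence $Y\supseteq V$ and $Y\perp X_2$, and $X_1$ does not grow inside $Y$. If $\dim Y\ge2$, then Lemma \ref{le:bezout} gives $\delta(X_1/B)\le w_1\delta(Y/B)\le w_1(I+3\kappa)$, and so $s_1\le9\kappa$.

Thus $Y$ is a curve and $X_1$ is a point $x$, with $\delta(Y/Bx)>0$. Moreover,
\[
\delta(x/BY)\ge\delta(x/B)-\delta(Y/B)\ge I+s_1-5\kappa .
\]
This exceeds $\delta(x/B)/3=I+s_1/3$. By Lemma \ref{le:curves}, there is a surface $\Sigma\ni x$, definable over $Bx$, with $\delta(x/B\Sigma)>2I$. Since the pair is closed, $\Sigma$ is not orthogonal to $X_2$. So a component $Y'$ of $\Sigma\cap X_2^\perp$ through $x$ has dimension at most one, and $x$ does not grow inside it over $B\Sigma$. Lemma \ref{le:bezout} gives
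\[
\delta(x/B\Sigma)\le2I(x;Y'/B\Sigma)\le2I(x;X_2/B\Sigma)\le2I,
\]
a contradiction.
\end{proof}

\paragraph{The steps.}
Put $\eta=e/1000$. Let $B$ be the current base and $K=K_B$, and suppose that the pair is closed over $B$, with both surpluses at least $e/4$. Identify $X_i$ with the coordinates of its span in a Grassmannian. A step starts with a tuple $z$ over $\RR^*$ that is algebraic over $K(X_1,X_2)$. Put
\[
d=\trdeg(z/K),\qquad d_i=\trdeg(z/K(X_i)),\qquad \lambda=d-d_1-d_2 .
\]
We will always have $d\le15$ and $\lambda\ge1$. Apply Lemma \ref{le:partition} with $y_i=X_i$, and replace $B$ by $Bc$. Since $\delta(c/B)\le16\eta$, the pair stays closed by Lemma \ref{le:stable}.

Let $e_i=\delta(c/BX_i)$ and $g=\delta(c/B)-e_1-e_2$. By (D1), the step lowers $I$ by $g$, and it lowers $\delta(X_i/B)$ by $g+e_{3-i}$. Up to errors of size $O(\eps)$, we have $g\ge\lambda u$, and the change in $s_i$ is at least
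\begin{equation}\label{eq:change}
\bigl((w_i-1)\lambda-d_{3-i}\bigr)u .
\end{equation}
Either $u=\eta$, or the step lowers $\trdeg(X_1X_2/K)$, which happens at most $30$ times. Since $I\ge0$, the number of steps is bounded in terms of $\eta$ and the initial value of $I$. We take $\eps$ so small that all the errors add up to less than $e/100$, and we ignore them from now on. To reach a contradiction, it is enough to show that there is always a step that keeps both surpluses at least $e/4$.

Let $\mathcal L_i$ be the locus of $X_i$ over $K$, that is, the smallest complex variety defined over $K$ that contains it. Put $\nu_i=\dim\mathcal L_i$ and $\mu=\nu_1+\nu_2-\trdeg(X_1X_2/K)$. \emph{A generic pair in $\mathcal L_1\times\mathcal L_2$ is not orthogonal.} Otherwise the span of all the members of $\mathcal L_1$ would be orthogonal to $X_2$. Then $(*)$ would make $X_1$ definable over $B$, contrary to $s_1>0$.

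In particular, $\mu\ge1$, so the choice $z=X_i$ is allowed. It has $\lambda=\mu$, and by \eqref{eq:change},
\begin{equation}\label{eq:onesided}
\text{$s_i$ changes by at least $(w_i\mu-\nu_i)u$, and $s_{3-i}$ by at least $\mu u$.}
\end{equation}
Other choices of $z$ come from the following lemma.

\begin{lemma}\label{le:witness}
For $i=1,2$, let $\mathcal Y_i$ be an algebraic family over $K$ that assigns a complex variety to each member of $\mathcal L_i$. Suppose that $z$ is an isolated point of $\mathcal Y_1(X_1)\cap\mathcal Y_2(X_2)$, and that this intersection is empty for a generic pair in $\mathcal L_1\times\mathcal L_2$. Then $\lambda\ge1$.
\end{lemma}

\begin{proof}
The locus of $X_i$ over the algebraic closure of $K(z)$ has dimension $\nu_i+d_i-d$. Let $(X_1',X_2')$ be a generic point of the product of these two loci, and let $\mathcal N$ be the locus of $(X_1',X_2',z)$ over the algebraic closure of $K$. Then $\mathcal N$ is irreducible of dimension $\nu_1+\nu_2-\lambda$, it contains $(X_1,X_2,z)$, and all of its points satisfy both incidences. Its projection to $\mathcal L_1\times\mathcal L_2$ has a fiber with an isolated point, so the image has the same dimension as $\mathcal N$. The image is not dense, so $\lambda\ge1$.
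\end{proof}

We now consider three cases, according to the types of $X_1$ and $X_2$. The types do not change during the process.

\paragraph{Neither variety is a conic.}
Here we find a step that lowers neither surplus. Note that $X_1\ne X_2$, since otherwise $s_1\le0$. If $X_2$ is a point on a line $X_1$, then $\nu_2\le\mu+1\le3\mu$, and $z=X_2$ works by \eqref{eq:onesided}. We exclude this possibility and its mirror image.

The span of $X_1$ and $X_2$ is isotropic. Choose complementary maximal isotropic subspaces $F,F'$, defined over $K$, such that $F'$ meets this span trivially, and identify $F'$ with the dual of $F$. The graphs of the skew maps $z\colon F\to F'$ are solids, and these maps form a six-dimensional affine space. Let $\mathcal A(X)$ be the set of $z$ whose graph meets $X$. For a point $x$ this is a $3$-flat. The flats of two distinct points are disjoint unless the points are orthogonal, and then they share at most a line.

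If $X_1$ and $X_2$ are points, their flats share exactly a line. Take a sufficiently general hyperplane $H$ over $K$, let $\mathcal Y_i(X)=\mathcal A(X)\cap H$, and let $z$ be the point where that line meets $H$. Lemma \ref{le:witness} gives $\lambda\ge1$. Also $d_1,d_2\le2$, so \eqref{eq:change} is nonnegative for both $i$.

If $X_1$ and $X_2$ are lines, let $\mathcal Y_i(X)$ be the set of $z$ whose graph contains $X$. This is a line. The two varieties span a subspace of dimension three or four, so exactly one graph contains both. For this $z$ we have $\lambda\ge1$ and $d_1,d_2\le1$, and again \eqref{eq:change} is nonnegative.

Suppose that $X_1$ is a line, spanned by $(f_1,\varphi_1)$ and $(f_2,\varphi_2)$, and that $X_2$ is a point $(f_0,\varphi_0)$. For $z\in\mathcal A(X_2)$, put $\psi_j=zf_j-\varphi_j$. By orthogonality, $\psi_j$ vanishes on $f_0$ and $f_j$, and $\psi_1(f_2)=-\psi_2(f_1)$. The graph of $z$ meets $X_1$ exactly when $\psi_1,\psi_2$ are dependent, that is, when $\psi_1(f_2)=0$. So $\mathcal A(X_1)\cap\mathcal A(X_2)$ is a plane. For a generic pair in $\mathcal L_1\times\mathcal L_2$, only one point of the line is orthogonal to the given point, so this intersection has dimension at most one.

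Take a sufficiently general flat $H$ of codimension two over $K$, and let $\mathcal Y_i(X)=\mathcal A(X)\cap H$. Then Lemma \ref{le:witness} applies to the point $z$ where the plane meets $H$. Since $\dim\mathcal A(X_1)=4$, we have $d_1\le2$ and $d_2\le1$. As $w_1=2$ and $w_2=3$, the quantity \eqref{eq:change} is nonnegative for both $i$.

\medskip
The remaining two cases use some linear algebra. Let $X_1^1,X_1^2,\dots$ be independent generic points of the locus of $X_1$ over the algebraic closure of $K(X_2)$. We call them the \emph{conjugates} of $X_1$. Let $\sigma_j$ be the dimension of the span of the first $j$ conjugates, and let $W$ be the span of the whole locus. Then $\sigma_j$ increases strictly until it reaches $\dim W$. The subspace $W$ is real and is definable over $BX_2$. By $(*)$, $X_2$ is a component of $\Omega\cap W^\perp$, so $X_2$ is algebraic over $K(W)$.

The first $j$ conjugates together with $X_2$ have transcendence degree $\nu_2+j(\nu_1-\mu)$ over $K$. Consequently,
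\begin{equation}\label{eq:copies}
\text{if $X_2$ is algebraic over $K(X_1^1,\dots,X_1^j)$, then $\nu_2\le j\mu$.}
\end{equation}
Recall also that the orthogonal complement of a conic is nondegenerate of dimension five. It cuts $\Omega$ in a smooth threefold with dense real points, which contains no complex plane.

\paragraph{Both varieties are curves, and one is a conic.}
We claim that $\nu_1,\nu_2\le3\mu$. By symmetry, it is enough to bound $\nu_2$, and we do so using \eqref{eq:copies} with $j=3$.

Suppose that $X_1$ is a conic. Either three conjugates span $W$, or $\sigma_3\ge5$. In the second case their orthogonal complement has dimension at most three and contains no isotropic subspace of dimension three. So it cuts the complex quadric in a curve, of which $X_2$ is a component.

Suppose that $X_1$ is a line and $X_2$ is a conic. By $(*)$ we have $W=X_2^\perp$. If $\sigma_2\le3$, then the lines of the locus meet pairwise, so they are coplanar or concurrent. Then their span has dimension at most three or is degenerate, which $W$ is not. Hence $\sigma_2=4$ and $\sigma_3=5$, so three conjugates span $W$. This proves the claim.

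Take $z=X_i$, where $s_i$ is the larger surplus. By \eqref{eq:onesided}, the sum $s_1+s_2$ does not decrease, the smaller surplus does not decrease, and the larger one drops by at most $15\eta$. So both surpluses stay at least $e-15\eta$.

\paragraph{One variety is a conic and the other is a point.}
Say that $X_1$ is the conic and $X_2=x$. If $\nu_2\le3\mu$, take $z=x$, which lowers neither surplus. If $\nu_2>3\mu$ and $s_1\ge e/2$, take $z=X_1$, which lowers $s_1$ by at most $15\eta$ and does not lower $s_2$. So $s_2\ge e$ throughout, and it remains to rule out the possibility that $\nu_2>3\mu$ and $s_1<e/2$.

Since $x$ lies on the threefold $\Omega\cap X_1^\perp$, we have $\nu_2-\mu\le3$. Hence $\mu=1$ and $\nu_2=4$. The conjugates $X_1^1$ and $X_1^2$ are distinct, for otherwise this threefold would be definable over $Bx$, and the pair would not be closed. Thus $x$ lies on a proper linear section of $\Omega\cap(X_1^1)^\perp$, and
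\[
2\ge\trdeg(x/K(X_1^1,X_1^2))=2\nu_1+2-\trdeg(X_1^1X_1^2/K)\ge2 .
\]
Equality holds throughout. So $(X_1^1,X_1^2)$ is generic in $\mathcal L_1\times\mathcal L_1$, and the section is a surface, which forces $\sigma_2=4$.

Any two of the $3$-dimensional subspaces parametrized by $\mathcal L_1$ therefore share a $2$-dimensional subspace. Hence they all lie in one $4$-dimensional subspace, or they all contain one $2$-dimensional subspace $S_0$. In the first case two conjugates span $W$, and \eqref{eq:copies} gives $\nu_2\le2$, which is false. So $S_0$ exists, and it is real and definable over $B$.

Apply Lemma \ref{le:model} to $x$ and $Y=\Omega\cap X_1^\perp$. We require every member of $\mathcal Y$ to be of the form $\Omega\cap S^\perp$, where $S\supset S_0$ is nondegenerate of dimension three. Since $s_1>0$, we have $\delta(X_1/Bx)>\delta(X_1/B)/2$, so $k\ge C\sqrt{|\mathcal Y|}$ once the $\eps$ of that lemma is small. Theorem \ref{th:rich} now gives $\delta(x/B)\le\frac32\delta(X_1/B)$. Subtracting $3I$ from both sides, we get $s_2\le\frac32s_1<\frac34e$. This contradiction completes the proof of Theorem \ref{th:structure}. \qed

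\medskip
\noindent{\bf Remark.} The weight $2$ of a conic cannot be lowered in this argument. In the example of two perpendicular planes with $m=n$, the point $\iota(a,q)$ lies on a hyperbola that is orthogonal to all of its neighbors. There are about $n^{4/3}$ such hyperbolas, while the graph has density about $n^{-2/3}$.

\section{The proof of Theorem \ref{th:rich}}\label{sec:rich}

In this section all objects are standard, and varieties are complex. Let $\Psi\subset\CC\mathbf P^5$ be the complex quadric of isotropic points of $S_0^\perp$. Each $S\in\mathcal S$ gives a hyperplane $H_S=S^\perp$ of $\CC\mathbf P^5$, and $H_S\cap\Psi$ is a smooth threefold. Hence $\Psi$ is smooth, or is a cone whose vertex is a point that lies on no $H_S$. We will discard $O(M^{3/2})$ points of $\mathcal X$ at a time, until none are left. Note that $M/k\le\sqrt M$.

\paragraph{Curves in many hyperplanes.}
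Suppose that some complex curve in $\Psi$ through $x$ lies in $H_S$ for at least $k/4$ members $S$ of $\mathcal S_x$. Let $T$ be the real subspace orthogonal to all of these members. It is not a line of $\Omega$, by hypothesis, so $\dim T\ge3$. If a real subspace $T'\supseteq T$ contains a real point of $\Omega$ other than $x$, then it contains a real line or conic of $\Omega$ through $x$. It is then orthogonal to fewer than $k/10$ members of $\mathcal S_x$. In particular, $x$ is the only real point of $\Omega$ in $T$.

Choose three of these members one at a time. As long as the orthogonal complement of those already chosen contains a real point of $\Omega$ other than $x$, we ask that the next choice lower its dimension. There are at least $0.15k$ options each time. After three choices, either this has stopped, or the complement has dimension three and equals $T$. In both cases the triple determines $x$. So there are $O((M/k)^3)$ such points $x$, and we discard them.

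Each remaining point on an irreducible curve $\Gamma\subset\Psi$ lies on at least $3k/4$ hyperplanes $H_S$ that do not contain $\Gamma$. By B\'ezout's theorem,
\begin{equation}\label{eq:curvecount}
|\mathcal X\cap\Gamma|=O\bigl(\sqrt M\deg\Gamma\bigr).
\end{equation}

\paragraph{A fibration by planes.}
Call distinct $S,S'\in\mathcal S_x$ \emph{twins} if $x\in S+S'$. In that case $x$ is the radical of $S+S'$, so the pair determines $x$. We discard the at most $10M^2/k$ points for which more than $k/10$ members of $\mathcal S_x$ have a twin. For each other point, let $\mathcal S'_x$ consist of the members with no twin, so that $|\mathcal S'_x|\ge0.9k$.

Fix a general plane $\Pi_0\subset\Psi$. The $3$-spaces containing $\Pi_0$ are parametrized by a point $p$ of a projective plane, and each cuts $\Psi$ in $\Pi_0$ and a residual plane $\Pi_p$. Each $x\in\mathcal X$ lies on one plane $\Pi_{p(x)}$, which is a general member of a one-parameter family of planes of $\Psi$ through $x$.

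The lines $H_S\cap\Pi_{p(x)}$, for $S\in\mathcal S'_x$, are distinct. Indeed, suppose that $H_S$ and $H_{S'}$ cut the same line on every plane of that family. Then $H_{S'}$ contains infinitely many lines through $x$ of the smooth threefold $H_S\cap\Psi$. These lines span its tangent space $(S+x)^\perp$. So $S'\subset S+x$, and $S,S'$ are twins.

Use general affine coordinates $p\in\CC^2$ on the base, and use a general linear projection to put affine coordinates $q\in\CC^2$ on the planes $\Pi_p$. This gives a birational parametrization of $\Psi$ of bounded degree, which is an isomorphism near each point of $\mathcal X$. The hyperplane $H_S$ becomes
\[
q_2=a_S(p)\,q_1+b_S(p),
\]
where $a_S$ and $b_S$ are rational functions of bounded degree that are regular at every $p(x)$. In the space $\CC^4$ with coordinates $(p,a,b)$, let $Y_S$ be the graph of $(a_S,b_S)$, and let
\[
L_x=\{(p(x),a,b): q_2(x)=a\,q_1(x)+b\}.
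\]
The lines $L_x$ are distinct, and $L_x$ meets the surfaces $Y_S$, for $S\in\mathcal S'_x$, in distinct points.

Vanishing on $Y_S$ imposes $O(E^2)$ linear conditions on a polynomial of degree $E$. So some nonzero polynomial $G(p,a,b)$ of degree $E=O(\sqrt M)$ vanishes on every $Y_S$. We may assume that $G$ is square-free and has no factor that depends only on $p$. Taking $C$ large, we have $E<k/2$, so every $L_x$ lies in the zero set $\ZZ(G)$.

There are at most $E^2$ values of $p$ for which $G(p,\cdot,\cdot)$ is identically zero. Each plane $\Pi_p$ contains $O(M/k)$ remaining points, because each of them lies on at least $0.9k$ of at most $M$ lines, two of them share at most one line, and $k\ge C\sqrt M$. We discard the $O(M^{3/2})$ points that lie over these values of $p$.

\paragraph{Reduction to surfaces.}
For a polynomial $f(p,a,b)$, put
\[
\Phi(f)=f_{aa}f_b^2-2f_{ab}f_af_b+f_{bb}f_a^2 .
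\]
This plays the role of the flecnode polynomial in \cite{GK15}. It vanishes on every $L_x$ that is contained in $\ZZ(f)$. If an irreducible factor $f$ of $G$ divides $\Phi(f)$, then the curve $f(p,\cdot,\cdot)=0$ is a union of lines for generic $p$, and hence for every $p$ for which it is a curve.

We claim that if $L_x$ lies in the zero set of such a factor, then it is a multiple component of the curve $G(p(x),\cdot,\cdot)=0$. Suppose that it is a simple component. Then for $p$ near $p(x)$, the curve $G(p,\cdot,\cdot)=0$ has a unique linear component $L(p)$ near $L_x$, and these lines make up $\ZZ(G)$ near all but at most $E$ points of $L_x$. So for at least $0.9k-E>k/4$ members $S$ of $\mathcal S'_x$, we have $(a_S(p),b_S(p))\in L(p)$ for all $p$ near $p(x)$. This means that $H_S$ contains the point of $\Pi_p$ that is dual to $L(p)$. These hyperplanes thus contain a common surface in $\Psi$ through $x$. But then $x$ was discarded at the start, which proves the claim.

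A multiple component lies in $\ZZ(G_a+\tau G_b)$ for every $\tau$, and for general $\tau$ this polynomial is coprime to $G$. Hence every remaining $L_x$ lies in $\ZZ(F_1,F_2)$, where $(F_1,F_2)$ is either $(G,G_a+\tau G_b)$, or $(f,\Phi(f))$ for an irreducible factor $f$ of $G$ that does not divide $\Phi(f)$. These are pairs of coprime polynomials of degree $O(E)$, and $\sum\deg F_1\deg F_2=O(E^2)$.

Let $Z$ be an irreducible component of one of these intersections, of degree $e$ and multiplicity $\nu$. By B\'ezout's theorem, $\sum e\nu=O(M)$. It is therefore enough to show that $Z$ contains $O(e\nu\sqrt M)$ of the lines $L_x$. If $Z$ projects to a single value of $p$, then $G(p,\cdot,\cdot)$ is identically zero, and those points were discarded. Two cases remain.

\paragraph{The projection of $Z$ is dense.}
In the $(a,b)$-plane over the field $\CC(p)$, the surface $Z$ is a closed point at which $F_1$ and $F_2$ meet with multiplicity $\nu$. Some partial derivative $F'$ of $F_1$ in $a$ and $b$, possibly $F_1$ itself, vanishes there to order exactly one. The local ideal $(F_1,F_2)$ contains the $\nu$th power of the maximal ideal. So one of $F_1,F_2$ vanishes to order at most $\nu$ along the smooth curve $F'=0$.

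Applying the derivation $F'_b\,\partial_a-F'_a\,\partial_b$ to it fewer than $\nu$ times, we obtain a polynomial $F''$ that vanishes to order exactly one along this curve. Then $F'$ and $F''$ vanish on $Z$, while $F'_bF''_a-F'_aF''_b$ does not. This Jacobian has degree $O(\nu E)$, and it vanishes on every $L_x\subset Z$. By B\'ezout's theorem, $Z$ contains $O(e\nu E)$ such lines.

\paragraph{The projection of $Z$ is a curve.}
Since $G$ has no factor that depends only on $p$, some partial derivative $F'$ of $G$ in $a$ and $b$ vanishes on $Z$ while $(F'_a,F'_b)$ does not vanish identically on $Z$. If $\Phi(F')$ does not vanish on $Z$, then $Z$ contains $O(eE)$ of the lines $L_x$.

Otherwise the general fiber of $Z$ is a union of lines. So $Z$ is swept out by a one-parameter family of lines, and every $L_x\subset Z$ belongs to the closure of this family. The dual points $(p,q)$ of these lines form a curve. At most $e$ of its points satisfy a general linear equation in $p$, as we see by cutting $Z$ with that equation and with $a=a_0$. At most $e$ of them satisfy a general linear equation in $q$, as we see by cutting $Z$ with $(a,b)=(a_0,b_0)$. The corresponding curve in $\Psi$ therefore has degree $O(e)$. By \eqref{eq:curvecount}, it contains $O(e\sqrt M)$ points of $\mathcal X$. This completes the proof of Theorem \ref{th:rich}. \qed

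\medskip
\noindent{\bf Remark.} Because of the ultrapower, the proof gives no explicit value for the constants in Theorems \ref{th:main} and \ref{th:quadruples}. For a single set it recovers the exponent $2/3$ of \cite{TYZ26}, but not the explicit error term of that paper or the constant factor of \cite{OAI26}.

\begin{thebibliography}{99}

\bibitem{BES19} S.~Bardwell-Evans and A.~Sheffer, A reduction for the distinct distances problem in $\RR^d$, \emph{J. Combin. Theory Ser. A} 166 (2019), 171--225.

\bibitem{BB12} S.~Barone and S.~Basu, Refined bounds on the number of connected components of sign conditions on a variety, \emph{Discrete Comput. Geom.} 47 (2012), 577--597.

\bibitem{BB21} M.~Bays and E.~Breuillard, Projective geometries arising from Elekes--Szab\'o problems, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 54 (2021), 627--681.

\bibitem{Bloom} T.~F.~Bloom, \emph{Erd\H os Problems}, \texttt{www.erdosproblems.com}.

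\bibitem{CFG15} D.~Conlon, J.~Fox, W.~Gasarch, D.~G.~Harris, D.~Ulrich, and S.~Zbarsky, Distinct volume subsets, \emph{SIAM J. Discrete Math.} 29 (2015), 472--480.

\bibitem{Ele95} G.~Elekes, Circle grids and bipartite graphs of distances, \emph{Combinatorica} 15 (1995), 167--174.

\bibitem{ES11} G.~Elekes and M.~Sharir, Incidences in three dimensions and distinct distances in the plane, \emph{Combin. Probab. Comput.} 20 (2011), 571--608.

\bibitem{ET05} G.~Elekes and C.~D.~T\'oth, Incidences of not-too-degenerate hyperplanes, \emph{Proc. 21st Symposium on Computational Geometry} (2005), 16--21.

\bibitem{Erd46} P.~Erd\H os, On sets of distances of $n$ points, \emph{Amer. Math. Monthly} 53 (1946), 248--250.

\bibitem{FPSSZ17} J.~Fox, J.~Pach, A.~Sheffer, A.~Suk, and J.~Zahl, A semi-algebraic version of Zarankiewicz's problem, \emph{J. Eur. Math. Soc.} 19 (2017), 1785--1810.

\bibitem{Guth15} L.~Guth, Distinct distance estimates and low degree polynomial partitioning, \emph{Discrete Comput. Geom.} 53 (2015), 428--444.

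\bibitem{GK15} L.~Guth and N.~H.~Katz, On the Erd\H os distinct distances problem in the plane, \emph{Ann. of Math.} 181 (2015), 155--190.

\bibitem{Hru13} E.~Hrushovski, On pseudo-finite dimensions, \emph{Notre Dame J. Form. Log.} 54 (2013), 463--495.

\bibitem{KSS75} J.~Koml\'os, M.~Sulyok, and E.~Szemer\'edi, Linear problems in combinatorial number theory, \emph{Acta Math. Acad. Sci. Hungar.} 26 (1975), 113--121.

\bibitem{Mat21} S.~Mathialagan, On bipartite distinct distances in the plane, \emph{Electron. J. Combin.} 28(4) (2021), P4.33.

\bibitem{OAI26} OpenAI, The higher-dimensional Erd\H os distinct-distances conjecture, preprint (2026), \texttt{github.com/openai/math}.

\bibitem{ST12} J.~Solymosi and T.~Tao, An incidence theorem in higher dimensions, \emph{Discrete Comput. Geom.} 48 (2012), 255--280.

\bibitem{Sze97} L.~Sz\'ekely, Crossing numbers and hard Erd\H os problems in discrete geometry, \emph{Combin. Probab. Comput.} 6 (1997), 353--358.

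\bibitem{TYZ26} J.~Tidor, H.-H.~H.~Yu, and D.~Zakharov, The Erd\H os distinct distances problem in $\RR^3$, arXiv:2608.14454 (2026).

\bibitem{Zahl19} J.~Zahl, Breaking the $3/2$ barrier for unit distances in three dimensions, \emph{Int. Math. Res. Not.} (2019), 6235--6284.

\end{thebibliography}

\end{document}
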